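\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[parfill]{parskip}
\usepackage[a4paper,margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\GG}{\mathscr G}
\newcommand{\Sk}{\mathcal S}
\newcommand{\0}{\mathbf 0}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\score}{sc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assum}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{The contact process on small-world geometric random graphs:\\ an exact criterion for an epidemic threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

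\begin{document}
\maketitle

\begin{abstract}
We determine for which degree distributions the contact process has an extinction phase on a geometric random graph with long edges. The vertices form a Poisson process on $\R^d$ and carry independent weights with a general law. Connection probabilities decay with the power $\delta d$ of the distance, where $1<\delta<2$. If the graph is supercritical, the critical infection rate is positive if and only if the degree $D$ of a typical vertex satisfies $\E\exp(cD^{\log_2(2/\delta)})<\infty$ for some $c>0$. In large boxes the same condition separates quasi-polynomial extinction at small rates from exponentially long survival at every rate.
\end{abstract}

\section{Introduction}
The contact process is the standard model for an infection that leaves no immunity. Its state is the set $\xi_t$ of infected vertices of a locally finite graph. Given an infection rate $\lambda>0$, its transitions are
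\begin{align*}
\xi&\to\xi\setminus\{x\} &&\text{at rate }1,\\
\xi&\to\xi\cup\{x\} &&\text{at rate }\lambda\,|\{y\in\xi:y\sim x\}|.
\end{align*}
The first thing to know about a network is whether it has an \emph{epidemic threshold}, that is, whether an infection with small enough $\lambda$ is certain to disappear. The lattice $\Z^d$ has one, and it also separates logarithmic from exponential extinction times in large boxes \cite{Lig}.

Vertices of large degree can destroy the threshold. This happens for preferential attachment graphs \cite{BBCS} and for the configuration model with power-law degrees \cite{CD,MVY}. On a supercritical Galton--Watson tree the question has a complete answer: the threshold is positive if and only if the offspring distribution has an exponential moment. Necessity is due to Huang and Durrett \cite{HD}, and sufficiency to Bhamidi, Nam, Nguyen and Sly \cite{BNNS}.

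For graphs embedded in space, the known results come from two sides. A positive threshold has been established for graphs with few long edges: by M\'enard and Singh \cite{MS} for Gilbert graphs and Delaunay triangulations, and by Can \cite{Can} and Jahnel, L\"uchtrath and M\"onch \cite{JLM1} for one-dimensional networks. A vanishing threshold has been established for several models with power-law degrees: by Linker et al.\ \cite{LMSV} for hyperbolic random graphs, by Gracar and Grauer \cite{GG} for a general class of ultrasmall geometric random graphs, and by Barnier et al.\ \cite{BHSV} for scale-free percolation. It also follows from a vanishing bond percolation threshold \cite{JLM2}.

In this work we find the exact boundary between the two behaviours for geometric random graphs in the small-world regime. We use a framework modelled on \cite{GG}, but do not prescribe the tail of the degrees. The following two models are the main examples. In both, the points of a Poisson process on $\R^d$ carry independent, identically distributed weights $w_x\geq1$.

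\paragraph{The soft Boolean model}
In this model from \cite{GGM}, the point $x$ has radius $w_x^{1/d}$. Each pair of points draws an independent factor $X$ with $\P(X>r)\asymp r^{-\delta d}$ as $r\to\infty$, and is joined if $|x-y|\leq X(w_x^{1/d}+w_y^{1/d})$.

\paragraph{Scale-free percolation}
In the continuum version of the model from \cite{DHH}, pairs are joined independently with probability $1-\exp(-\nu(w_xw_y)^\delta|x-y|^{-\delta d})$, where $\nu>0$. Constant weights give long-range percolation.

The small-world regime is $1<\delta<2$. Throughout the paper we write
\[
\eta:=\log_2(2/\delta)\in(0,1),\qquad \Delta:=1/\eta .
\]
Biskup \cite{Bis} discovered that graph distances in long-range percolation then grow like the power $\Delta$ of the logarithm of the Euclidean distance. See \cite{BL} for the sharp order and \cite{Tra} for the growth of balls. In Section~\ref{sec:surv} we prove that the same exponent decides the existence of an epidemic threshold: there is one exactly when the degree has a stretched exponential moment of order $\eta$, see Theorem~\ref{thm:main}. In Section~\ref{sec:finite} we prove the corresponding dichotomy for extinction times in boxes, see Theorem~\ref{thm:finite}.

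\subsection{Framework}
Let $d\geq1$ and let $W$ be a random variable with law $\mu$ on $[1,\infty)$. The vertex set of the graph $\GG$ is a Poisson process on $\R^d\times[1,\infty)$ with intensity $\mathrm dx\,\mu(\mathrm dw)$. A vertex $\x=(x,w)$ has \emph{location} $x$ and \emph{weight} $w$. Given the vertices, each pair $\x=(x,w)$, $\y=(y,v)$ is joined independently with probability $p(\x,\y)$. Here $p$ is symmetric, measurable and invariant under translations of $\R^d$.

Adding a vertex $\0=(0,W)$ with an independent weight gives the Palm version $\GG_\0$, with law $\P_\0$. We write $D$ for the degree of $\0$.

\begin{assum}\label{ass}
We have $\E_\0D<\infty$, and there are $\delta\in(1,2)$, $\sigma\geq1$ and $\alpha,\kappa>0$ such that
\[
\alpha\Big(1\wedge\frac{(w\vee v)^\delta}{|x-y|^{\delta d}}\Big)\leq p(\x,\y)\leq\kappa\,\frac{(w\vee v)^\delta(w\wedge v)^{\sigma\delta}}{|x-y|^{\delta d}} .
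\]
\end{assum}

For $1<\delta<2$ and $\E W<\infty$, both examples satisfy this with $\sigma=1$. The translation invariant models of \cite{GG} with $\delta<2$, including the age-dependent random connection model, satisfy it with Pareto weights.

We call $\GG$ \emph{supercritical} if, for some $q<1$, the graph with connection function $qp$ has an infinite component with positive probability. Both examples are supercritical once $X$, respectively $\nu$, is multiplied by a large constant. For $d=1$ this follows from \cite{NS}. Without an infinite component the infection dies out at every rate.

\begin{remark}
Our survival results use only local finiteness through $\E_\0D<\infty$, the lower bound on $p$, and supercriticality. Our extinction results do not use supercriticality.
\end{remark}

\subsection{The contact process and its graphical representation}
We construct the process from independent Poisson processes in time: \emph{recovery marks} at rate $1$ on each vertex, and \emph{arrows} at rate $\lambda$ on each directed edge. An \emph{infection path} moves forward in time, avoids recovery marks, and makes finitely many jumps, each along an arrow. The set $\xi^A_t$ consists of the vertices reached at time $t$ by an infection path from $A$ at time $0$. The \emph{extinction time} is $\tau^A:=\inf\{t:\xi^A_t=\emptyset\}$.

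In this construction $\xi^A_t=\bigcup_{x\in A}\xi_t^x$, and $\xi_t^A$ decreases when we pass to a subgraph. Moreover, $\tau^A$ is the increasing limit of the extinction times along any exhaustion by finite subgraphs. See \cite{Lig} for background. We use $\P$ and $\P_\0$ also for the joint laws of graph and process. Unnumbered constants $c,C>0$ may change from line to line.

\section{Non-extinction probability}\label{sec:surv}
Define
\[
\Gamma(\lambda):=\P_\0(\tau^\0=\infty),\qquad\lambda_c:=\inf\{\lambda>0:\Gamma(\lambda)>0\}.
\]
A supercritical graph has $\lambda_c<\infty$, since the process survives on an infinite path when $\lambda$ is large.

\begin{theorem}\label{thm:main}
Let $\GG$ be supercritical and satisfy Assumption~\ref{ass}. Then $\lambda_c>0$ if and only if
\begin{equation}\label{eq:M}
\E_\0\exp\big(c\,D^{\log_2(2/\delta)}\big)<\infty\quad\text{for some }c>0.
\end{equation}
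\end{theorem}

For instance, if $-\log\P(W>w)\asymp w^a$, then $\lambda_c=0$ for $a<\eta$ and $\lambda_c>0$ for $a\geq\eta$. Given $\delta$, the criterion does not depend on the dimension, the edge density or the form of the kernel. As $\delta\downarrow1$ the exponent $\eta$ tends to one, the value for Galton--Watson trees. As $\delta\uparrow2$ it tends to zero.

The exponent has a simple explanation. A star with $k$ leaves holds the infection for a time exponential in $k$, which is long enough to send it along a path of order $k$ edges. A ball of that radius contains $\exp(\Theta(k^\eta))$ vertices. If \eqref{eq:M} fails, then for suitable large $k$ this ball contains further stars of size $k$, and the infection can move from star to star.

The converse is harder. An annealed count of infection paths or subtrees diverges as soon as $W$ has no exponential moment. Also, stars of different sizes might cooperate. For $a=\eta$, each dyadic class of weights can on its own contribute order $n$ to the total weight of a connected set of $n$ vertices, and the number of classes is unbounded. The main step of the paper, Lemma~\ref{lem:weight}, shows that all classes together still contribute only order $n$. This is a bound on greedy animals in the sense of \cite{CGGK}.

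We use \eqref{eq:M} in the equivalent form
\begin{equation}\label{eq:MW}
\E\exp(cW^\eta)<\infty\quad\text{for some }c>0.
\end{equation}
To see the equivalence, note that Assumption~\ref{ass} and $p\leq1$ give
\begin{equation}\label{eq:deg}
cw\leq\int_{\R^d}p(\x,\y)\dd y\leq Cwv^\sigma .
\end{equation}
Given $W$, the degree is therefore Poisson with a mean $\Lambda$ between $cW$ and $CW\,\E W^\sigma$. One direction follows from $\P_\0(D\geq\Lambda/2\mid W)\geq1/2$ for $\Lambda\geq8$. The other follows from $D^\eta\leq(2\Lambda)^\eta+1+(D-2\Lambda)^+$ and $\E_\0[e^{(D-2\Lambda)^+}\mid W]\leq2$.

\begin{remark}
We do not determine the behaviour at $\lambda=\lambda_c$ when $\lambda_c>0$, the order of $\Gamma(\lambda)$ when $\lambda_c=0$, or the exact criterion for $\delta\geq2$.
\end{remark}

\subsection{Lower bound}

\begin{prop}\label{prop:lower}
Let $\GG$ be supercritical and satisfy Assumption~\ref{ass}. If \eqref{eq:MW} fails, then $\Gamma(\lambda)>0$ for every $\lambda>0$.
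\end{prop}

As in \cite{GG,HD,LMSV}, we look for stars arranged along a line. A \emph{$(k,r)$-line} of length $m\in\N\cup\{\infty\}$ is a sequence of $m$ disjoint finite vertex sets $S_1,S_2,\dots$ with two properties. Each $S_i$ contains a star with $k$ leaves, and the centres of the stars in $S_i$ and $S_{i+1}$ are joined by a path of at most $r$ edges inside $S_i\cup S_{i+1}$. The next lemma is of a standard type, compare \cite{BBCS,HD,MVY}. We prove the form that we need.

\begin{lemma}\label{lem:stars}
For every $\lambda>0$ there is $\beta>0$ such that the following holds for all large $k$.
\begin{enumerate}
\item[(a)] On a graph containing an infinite $(k,\beta k)$-line, the process started from the first centre survives with positive probability.
\item[(b)] On a graph containing a $(k,\beta k)$-line of length $m\geq2$, the process started from all vertices is alive at time $e^{m/2}$ with probability at least $1-2e^{-m/2}$.
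\end{enumerate}
\end{lemma}

\begin{proof}
Let $a:=e^{-1}(1-e^{-\lambda/2})/4$ and call a star \emph{lit} if at least $ak$ of its leaves are infected. We first show that, for some $c_*=c_*(\lambda)>0$ and large $k$,
\begin{equation}\label{eq:lit}
\text{a lit star is lit one time unit later with probability at least }1-e^{-c_*k}.
\end{equation}
Fix $\lceil ak\rceil$ infected leaves. Except with probability $e^{-ck}$, at least $ak/3$ of them have no recovery mark in $[0,1]$. They reinfect the centre at rate at least $u:=\lambda ak/3$. Let $Y$ be the time in $[0,1]$ during which the centre is healthy, counting only these reinfections. Then $Y$ is dominated by a sum of $R+1$ independent exponential variables of rate $u$, where $R$ is Poisson with mean one. Hence $\E e^{uY/2}\leq\E2^{R+1}=2e$, and $\P(Y>1/2)\leq2e^{1-u/4}$. Given $Y\leq1/2$, each of the at least $k/2$ other leaves independently has probability at least $4a$ of being infected by the centre and having no recovery mark. A Chernoff bound gives \eqref{eq:lit}.

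Let $L:=\lfloor\beta k\rfloor+2$ and $\chi:=e^{-2}(1-e^{-\lambda})$. In one time unit the infection crosses a prescribed edge, or stays at its vertex, with probability at least $\chi$. An infected centre lights its star within one time unit with probability at least $\chi/2$. So a lit star lights a given adjacent star $L$ time units later with probability at least $\chi^L/2$. Choose $\beta$ so that this exceeds $e^{-c_*k/4}$ for large $k$, and set $t_*:=L\lceil e^{c_*k/2}\rceil$.

Suppose star $i$ is lit, and run the process from its infected leaves inside $S_{i-1}\cup S_i\cup S_{i+1}$, omitting indices outside the line. By the Markov property, the stars $i-1,i,i+1$ are all lit after time $t_*$, except with probability
\[
3t_*e^{-c_*k}+2(1-e^{-c_*k/4})^{t_*/L},
\]
which tends to zero as $k\to\infty$. Given the past, these events are independent for sets of indices at distance at least three. By \cite{LSS}, a field of indicators with bounded dependence range and marginals close enough to one dominates an independent field of any given density below one. So the lit stars at times $0,t_*,2t_*,\dots$ dominate the following process, with $\zeta$ as small as we wish. At each step every site is independently \emph{closed} with probability $\zeta$, and each occupied site $i$ that is not closed makes $i-1,i,i+1$ occupied at the next step.

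We finish with the usual contour argument \cite{Dur}. Start with $\{1,\dots,m\}$ occupied and draw a unit square around each space-time point, with time pointing up. If the process dies out, there is a self-avoiding path along the sides of the squares with occupied squares on its right and vacant ones on its left. It starts on the left boundary. It ends on the right boundary in case (b), and at $(m+\frac12,-\frac12)$ in case (a).

Let the path have length $l\geq m$, with $l_1$ steps to the right and $l_2$ pairs of consecutive vertical steps. There are at most $l_1$ steps to the left, so $l\leq4l_1+1+l_2$. The site below a step to the right is closed. So is the lower occupied site next to a vertical pair. Thus the path determines at least $\max(l_1,l_2/2)\geq(l-1)/6$ closed sites. For small $\zeta$,
\[
\sum_{l\geq m}4^l\zeta^{(l-1)/6}\leq e^{-m}\quad\text{for all }m\geq2 .
\]
In case (b), extinction within $\lceil e^{m/2}\rceil$ steps leaves at most that many starting points for the path, and the claim follows. In case (a) the endpoint is fixed. We take $m=2$ and note that the first centre lights the first two stars with positive probability.
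\end{proof}

We now construct sets of volume $e^{ch}$ and graph diameter $O(h^\Delta)$. The argument combines Berger's renormalisation \cite{Ber} with the doubly exponential scales of \cite{Bis,BL}. We cannot afford an error in the exponent $\Delta$, so all losses are made summable.

Let $q$ be as in the definition of supercriticality. We can realise within $\GG$ two graphs $\GG'$ and $\GG''$ that are independent given the vertices and have connection functions $qp$ and $(1-q)p$. We call the edges of $\GG''$ \emph{spare}. Put $c_0:=(1-q)\alpha d^{-\delta d/2}$. Two disjoint sets of $n_1$ and $n_2$ vertices in a cube of volume $V\geq1$ have no spare edge between them with probability at most
\begin{equation}\label{eq:spare}
\exp(-c_0n_1n_2V^{-\delta}).
\end{equation}

An \emph{$h$-cube} is a dyadic cube of side $2^h$ and volume $V_h:=2^{dh}$. For a large integer $h_0$ define $h_{j+1}:=\lfloor(2h_j-\sqrt{h_j})/\delta\rfloor$. This sequence grows at least geometrically, so $\sum_jh_j^{-1/2}\to0$ as $h_0\to\infty$. Since $h_{j+1}\geq\frac2\delta h_j(1-2h_j^{-1/2})$, for large $h_0$ we have
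\begin{equation}\label{eq:scales}
2^j\leq h_j^\Delta,\qquad h_j<h_{j+1}\leq2h_j,\qquad V_{h_j}^2V_{h_{j+1}}^{-\delta}\geq2^{d\sqrt{h_j}} .
\end{equation}

\begin{lemma}\label{lem:core}
There are $\rho>0$ and $h_0,K\in\N$ such that we can assign to every $h_j$-cube $Q$ a set of vertices located in $Q$, its \emph{core}, with the following properties.
\begin{enumerate}
\item[(a)] The core has expected size at least $2\rho V_{h_j}$, and has at most $V_{h_0}$ vertices in each $h_0$-cube.
\item[(b)] Any two of its vertices are joined by a path of at most $(K+1)h_j^\Delta$ edges in the $K$-neighbourhood of $Q$.
\item[(c)] It is determined, by the same rule for all $h_j$-cubes, by the restrictions of $\GG'$ and $\GG''$ to the vertices of weight at most $K$ in that neighbourhood.
\end{enumerate}
\end{lemma}

\begin{proof}
An irreducible stationary marked random connection model with finite mean degree has at most one infinite component \cite{CL}. The graph $\GG'$ is irreducible because $p>0$. Let $\vartheta>0$ be the intensity of its infinite component.

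For an $h_0$-cube $Q$, consider $\GG'$ restricted to the vertices of weight at most $K$ in the $K$-neighbourhood of $Q$. Let the core be a largest set of at most $V_{h_0}$ of these vertices that lie in $Q$ and have pairwise distance at most $K$ in this graph. Break ties lexicographically. By uniqueness and monotone convergence, the limit of its expected size as $K\to\infty$ is at least $\vartheta V_{h_0}-V_{h_0}^{1/2}$. Here the last term bounds the expected excess of the Poisson number of points in $Q$ over its mean. Write $u_j$ for the expected size of the core of an $h_j$-cube divided by $V_{h_j}$. Choosing first $h_0$ and then $K$ large, we get $u_0\geq3\vartheta/4$.

Inside an $h_{j+1}$-cube, keep those cores of $h_j$-cubes that have at least $V_{h_j}/h_j$ vertices. If every two of them are joined by a spare edge, the new core is their union. Otherwise it is empty. Spare edges between different $h_j$-cubes have not been inspected before. So by \eqref{eq:spare} and \eqref{eq:scales}, the conditional probability of failure is at most
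\[
2^{4dh_j}\exp\big(-c_0h_j^{-2}2^{d\sqrt{h_j}}\big)\leq1/h_j .
\]
Hence $u_{j+1}\geq u_j-2/h_j$, and $u_j\geq\vartheta/2$ for all $j$ if $h_0$ was chosen large enough. This gives (a) with $\rho=\vartheta/4$. A bound $r$ on the distances within a core becomes $2r+1$ in one step, so (b) follows from $2^j\leq h_j^\Delta$. Property (c) holds by construction.
\end{proof}

Now fix $\lambda>0$, let $\beta$ be as in Lemma~\ref{lem:stars}, and suppose that \eqref{eq:MW} fails. Put $c_1:=2^{-d-2}c_0\rho$ and choose $\varepsilon>0$ with $2(K+1)(4\varepsilon)^\Delta<\beta c_1$. There are arbitrarily large $k$ with
\[
\P(W\geq k)\geq\exp(-\varepsilon k^\eta).
\]
We take such a $k$, as large as the following arguments require. Let $h$ be the first $h_j$ with $h_j\geq2\varepsilon k^\eta$. Then $h\leq4\varepsilon k^\eta$, and $V_h\P(W\geq k)\to\infty$ along these $k$.

Call the $(h+2)$-cubes \emph{cells}. In each cell fix an $h$-cube $Q$, in the same relative position, that does not touch the boundary. The $K$-neighbourhood of $Q$ lies in the cell, and we refer to the core of $Q$ as the core of the cell. A cell is \emph{good} if its core has at least $\rho V_h$ vertices and some vertex in $Q$ has spare edges to at least $c_1k$ of them. A \emph{chain} is a sequence of distinct good cells in which the cores of consecutive cells are joined by a spare edge.

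\begin{lemma}\label{lem:good}
Each cell is good with probability at least $\rho/2$. A chain of length $m$ yields a $(k',\beta k')$-line of length $m$, where $k':=\lceil c_1k\rceil$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:core}(a), the core has at least $\rho V_h$ vertices with probability at least $\rho$. On this event split $Q$ into dyadic cubes of volume $V\in(2^{-d}k,k]$. Each contains at most $V$ core vertices, so a fraction at least $\rho/2$ of them contain at least $\rho V/2$. The vertices of weight at least $k>K$ are independent of the core. One of them lies in such a cube with probability at least $1-\exp(-\frac\rho2V_h\P(W\geq k))$. It has a spare edge to each core vertex of that cube independently with probability at least $c_0$, and $c_0\rho V/2\geq2c_1k$. So the conditional probability that the cell is good tends to one as $k\to\infty$.

In a chain, consecutive centres are joined within their two cells by a path of at most $2(K+1)h^\Delta+3\leq\beta c_1k$ edges.
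\end{proof}

Let $B_H:=V_H/V_{h+2}$ be the number of cells in an $H$-cube. A possibly empty chain in a cube is \emph{local} if it is determined by the restrictions of $\GG'$ and $\GG''$ to that cube.

\begin{lemma}\label{lem:chain}
Let $H\geq h+2$ and $c_2:=16^{-d}c_0\rho^2$.
\begin{enumerate}
\item[(a)] Suppose that $J$ distinct $H$-cubes lie in a cube of volume $V$ and carry local chains of lengths $X_1,\dots,X_J$. Given the configuration in each of them, their union contains a chain of length at least $\sum_iX_i-2JB_H/H^2$, except with probability $J\exp(-c_2H^{-4}V_H^2V^{-\delta})$.
\item[(b)] Every $H$-cube carries a local chain of expected length at least $\rho B_H/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $y:=\lceil B_H/H^2\rceil$. Discard the chains with fewer than $2y-1$ cells and order the others. For each consecutive pair, look for a spare edge from the cores of the last $y$ cells of the first chain to the cores of the first $y$ cells of the second. Each side has at least $y\rho V_h\geq4^{-d}\rho V_H/H^2$ vertices, so \eqref{eq:spare} gives the stated failure probability. If all these edges exist, we concatenate the chains along them. Each of the $J$ chains loses at most $2y-2\leq2B_H/H^2$ cells.

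(b) For $H=h+2$, Lemma~\ref{lem:good} gives expected length at least $\rho/2$. To pass from $H$ to $H+1$, apply (a) with $J=2^d$ and $V=2^dV_H$. Since $\delta<2$ and $h$ is large, the failure probability is at most $H^{-2}$. So the expected fraction of cells on the chain drops by at most $3/H^2$. The total loss is at most $3/h\leq\rho/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\pi_m$ be the probability that a given cell is the first cell of a chain of length $m$. A chain of length $X$ contains at least $X-m$ such cells. Hence $B_H\pi_m\geq\rho B_H/4-m$ for all $H$, and so $\pi_m\geq\rho/4$. With probability at least $\rho/4$, a given cell therefore starts arbitrarily long chains. Each cell is joined to finitely many others, so by K\"onig's lemma it then starts an infinite chain.

By Lemmas~\ref{lem:good} and~\ref{lem:stars}(a), with positive probability $\GG$ has a vertex from which the infection can survive. Mecke's formula \cite{LP} and translation invariance give $\Gamma(\lambda)>0$.
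\end{proof}

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
Suppose that Assumption~\ref{ass} and \eqref{eq:MW} hold. There are constants $\lambda_0,C>0$ and a function $Z\geq3$ of the rooted graph $\GG_\0$, with $\E_\0Z<\infty$, such that for all $\lambda\leq\lambda_0$,
\[
\E_\0[\tau^\0\mid\GG_\0]\leq\exp\big(C(\log Z)^\Delta\big).
\]
In particular $\Gamma(\lambda)=0$ for $\lambda\leq\lambda_0$.
\end{prop}

Propositions~\ref{prop:lower} and~\ref{prop:upper} together prove Theorem~\ref{thm:main}.

We first remove time from the problem by comparison with a reversible process. The comparison adapts Puha's process on trees \cite{Puha} to general graphs. Suppressing recoveries above infected descendants is also a key device in \cite{BNNS}, and we claim no novelty for this step. We write $|T|$ for the number of vertices of a tree $T$.

\begin{lemma}\label{lem:trees}
For every vertex $o$ of a locally finite graph, $\E\tau^o\leq\sum_T\lambda^{|T|-1}$. The sum runs over the finite subtrees containing $o$.
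\end{lemma}

\begin{proof}
By monotone convergence we may take the graph finite. Define a process of subtrees rooted at $o$, starting from $\{o\}$. An arrow from a vertex $x$ of the tree to a vertex $y$ outside it adds $y$ as a child of $x$. A recovery mark at a vertex without children removes that vertex. All other marks and arrows are ignored. The tree contains $\xi^o_t$ at all times, so the time $\tau'$ at which it becomes empty is at least $\tau^o$.

Add a transition from $\emptyset$ to $\{o\}$ at rate one. The resulting chain is irreducible. It is reversible for the measure that gives mass $1$ to $\emptyset$ and mass $\lambda^{|T|-1}$ to $T$. The stationary probability of $\emptyset$ is therefore $(1+\sum_T\lambda^{|T|-1})^{-1}$. By the renewal theorem it is also $(1+\E\tau')^{-1}$.
\end{proof}

Next we introduce a first moment that is finite under \eqref{eq:MW}. Fix $b>0$ with $m_0:=\E\exp(2bW^\eta)<\infty$. The \emph{level} of a pair of vertices $\x=(x,w)$, $\y=(y,v)$ is
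\[
\ell=\ell(\x,\y):=1+\log^+\big(|x-y|^d\big).
\]
We give the ordered pair the value
\begin{equation}\label{eq:omega}
\omega(\x,\y):=\frac{e^{-\ell}}{\ell^2}+\mathbf 1\{\x\sim\y\}\Big(\frac{e^{(\delta-1)\ell}}{\ell^2(wv)^{\sigma\delta}}+\frac1{v^\sigma}\Big).
\end{equation}
Assumption~\ref{ass} gives $p(\x,\y)\leq C(wv)^{\sigma\delta}e^{-\delta\ell}$, and $\int_{\R^d}\ell^{-2}e^{-\ell}\dd y<\infty$. Let $\bar\omega$ be obtained from $\omega$ by replacing the indicator with $p(\x,\y)$. Using also \eqref{eq:deg}, we find $C_1\geq1$ such that
\begin{equation}\label{eq:omegabar}
\int_{\R^d}\bar\omega(\x,\y)\dd y\leq C_1w\qquad\text{for all }\x\text{ and }v .
\end{equation}

A \emph{skeleton} is a finite tree, rooted at $\0$, on a set of vertices of $\GG_\0$. Its edges are called \emph{links} and are directed away from the root. They need not be edges of $\GG_\0$. For $j\in\N$, the \emph{score} of a skeleton $\Sk$ is
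\[
\score_j(\Sk):=\prod_{\text{links }(\x,\y)}\frac{\omega(\x,\y)}{jC_1m_0}\ \prod_{(x,w)\in\Sk}\exp\Big(2bw^\eta-\frac wj\Big).
\]

\begin{lemma}\label{lem:score}
For every $j\in\N$ we have $\E_\0\sum_\Sk\score_j(\Sk)\leq m_0$.
\end{lemma}

\begin{proof}
Let $F_n(w)$ be the expected total score of the skeletons of height at most $n$ when the root $\x$ has weight $w$, leaving out the vertex factor of the root. Then $F_0=1$. The vertices of a skeleton are distinct, and different links involve different pairs. So the multivariate Mecke formula \cite[Theorem~4.4]{LP} applies, with $\omega$ replaced by $\bar\omega$. Summing over the number $i$ of children of the root, with a factor $1/i!$, gives
\[
F_{n+1}(w)=\exp\Big(\frac1{jC_1m_0}\iint\bar\omega(\x,\y)\,e^{2bv^\eta-v/j}F_n(v)\dd y\,\mu(\mathrm dv)\Big).
\]
By \eqref{eq:omegabar} and induction, $F_n(w)\leq e^{w/j}$. Now multiply by the vertex factor of the root, average over $w$ and let $n\to\infty$.
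\end{proof}

Define
\[
Z:=3+\sum_{j\geq1}j^{-2}\sum_\Sk\score_j(\Sk).
\]
Then $\E_\0Z<\infty$ and
\begin{equation}\label{eq:Z}
\score_j(\Sk)\leq j^2Z\qquad\text{for all }j\text{ and }\Sk .
\end{equation}
This is the only probabilistic input to the following lemma. We write $w(T)$ for the sum of the weights in $T$.

\begin{lemma}\label{lem:weight}
There is a constant $M$ such that every finite subtree $T$ of $\GG_\0$ containing $\0$ satisfies
\[
w(T)\leq M|T|+M(\log Z)^\Delta .
\]
\end{lemma}

We postpone its proof and first deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
A subtree $T$ containing $\0$ is a skeleton, and each of its links has value at least $v^{-\sigma}$. Let $c_3:=\inf_{v\geq1}v^{-\sigma}e^{2bv^\eta}/(C_1m_0)>0$ and $\lambda_0:=c_3e^{-M}$. By Lemma~\ref{lem:weight},
\[
\score_1(T)\geq c_3^{|T|}e^{-w(T)}\geq\lambda_0^{|T|}\exp\big(-M(\log Z)^\Delta\big).
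\]
Summing over $T$ gives $\sum_T\lambda^{|T|-1}\leq\lambda_0^{-1}Z\exp(M(\log Z)^\Delta)$ for $\lambda\leq\lambda_0$. Lemma~\ref{lem:trees} completes the proof.
\end{proof}

To prove Lemma~\ref{lem:weight}, we build from $T$ one skeleton for each resolution $s\geq0$. It retains the heavy vertices and the edges of level above $s$ that lead to them. We then integrate the logarithm of \eqref{eq:Z} over $s$. The measure of integration is chosen so that the gains from long edges cancel the costs of skipping short ones. The next lemma expresses this cancellation and is purely deterministic.

Put $g:=\delta/2$, so that $2g^\Delta=1$. Fix $\theta$ with $\max(1,\Delta-1)<\theta<\Delta$, and for $u\geq0$ let
\[
\Phi(u):=u^\Delta+u^\theta,\qquad\psi(u):=\Phi'(gu),\qquad r(u):=A\log(u+s_0).
\]
The constants $A>0$ and $s_0\geq3$ will be chosen later. Note that $\Phi$ is convex, $\psi$ is increasing and $\psi(0)=0$.

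Let $P$ be a path whose edges $e$ have levels $\ell_e\geq1$. Deleting the edges with $\ell_e>s$ cuts $P$ into \emph{$s$-segments}. For a segment $R$, let $\ell(R)$ be the largest level in $R$, or $0$ if $R$ is a single vertex. Set
\[
U_P(s):=\sum_{s\text{-segments }R}\ell(R)-\sum_{e:\,\ell_e>s}\big((\delta-1)\ell_e-r(\ell_e)\big).
\]

\begin{lemma}\label{lem:path}
There is $C'=C'(\delta,\theta,A,s_0)$ such that, for every path $P$ with $m$ edges and every $t\geq0$,
\[
\int_0^tU_P(s)\psi'(s)\dd s\leq t\psi(t)+C'm .
\]
\end{lemma}

\begin{proof}
The value of $C'$ may increase during the proof. Remove all edges, and put back those of level at most $t$ one at a time, in non-decreasing order of level. Inserting $e$ merges two segments, of levels $a_e$ and $b_e$ say, into one of level $\ell_e$. This decreases the expression defining $U_P$ by
\[
f_e:=a_e+b_e-\delta\ell_e+r(\ell_e).
\]
Hence $U_P(s)=U_P(t)+\sum_{s<\ell_e\leq t}f_e$ for $s\leq t$, and
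\begin{equation}\label{eq:abel}
\int_0^tU_P(s)\psi'(s)\dd s=\psi(t)U_P(t)+\sum_{\ell_e\leq t}\psi(\ell_e)f_e .
\end{equation}

By convexity,
\begin{equation}\label{eq:tangent}
\psi(u)(a-gu)\leq\Phi(a)-\Phi(gu)\qquad\text{for all }a,u\geq0 .
\end{equation}
Moreover, $2\Phi(gu)=\Phi(u)+(2g^\theta-1)u^\theta$ with $2g^\theta>1$, and $\psi(u)r(u)=o(u^\theta)$ as $u\to\infty$. Applying \eqref{eq:tangent} to $a_e$ and to $b_e$, with $u=\ell_e$, therefore gives
\[
\psi(\ell_e)f_e\leq\Phi(a_e)+\Phi(b_e)-\Phi(\ell_e)+C' .
\]
These terms telescope over the successive mergers. So the last sum in \eqref{eq:abel} is at most $C'm-\sum_R\Phi(\ell(R))$, where $R$ runs over the $t$-segments.

By \eqref{eq:tangent}, each $t$-segment satisfies
\[
\psi(t)\ell(R)-\Phi(\ell(R))\leq\Psi(t):=gt\psi(t)-\Phi(gt)\leq t\psi(t).
\]
The number of $t$-segments exceeds the number of edges with $\ell_e>t$ by one. Thus \eqref{eq:abel} is at most
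\[
t\psi(t)+C'm+\sum_{\ell_e>t}\Big[\Psi(t)-\psi(t)\big((\delta-1)\ell_e-r(\ell_e)\big)\Big].
\]
It remains to bound the square bracket from above, uniformly in $\ell_e>t\geq0$. For bounded $t$ this holds because $(\delta-1)u-r(u)$ is bounded below. As $t\to\infty$,
\[
\frac{\Psi(t)}{t\psi(t)}\to g(1-\eta),\qquad\frac1t\inf_{u>t}\big((\delta-1)u-r(u)\big)\to2g-1 .
\]
The inequality $g(1-\eta)<2g-1$ is equivalent to $1/g-1<\log_2(1/g)$. This holds by strict concavity of the logarithm, since $1<1/g<2$. So the bracket is negative for large $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
In this proof, constants denoted by $C$ do not depend on $s_0$.

\emph{Step 1: decomposition into paths.}
List the vertices of $T$ as $\z_1,\dots,\z_n$, with weights $w_1\geq\dots\geq w_n$. Let $T_0:=\{\0\}$, and let $T_i$ be the smallest subtree of $T$ containing $\0,\z_1,\dots,\z_i$. If $\z_i\notin T_{i-1}$, the vertices of $T_i\setminus T_{i-1}$ form a path $P_i$ that ends in $\z_i$. It is attached to $T_{i-1}$ by a single edge, its \emph{stem}, which we do not count as an edge of $P_i$. If $\z_i\in T_{i-1}$, let $P_i$ be empty and $U_{P_i}:=0$. The paths $P_i$ are vertex-disjoint. Put
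\[
t_i:=bw_i^\eta/5 .
\]

\emph{Step 2: the skeleton at resolution $s$.}
Let $0\leq s<t_1$, and let $I\geq1$ be the number of indices with $t_i>s$. Call an edge of $P_1,\dots,P_I$ \emph{long} if its level exceeds $s$, and let $N$ be the number of long edges. In $T_I$, mark the root, the vertices $\z_1,\dots,\z_I$, and both ends of every stem and of every long edge. Link each marked vertex other than the root to its nearest marked ancestor. This defines a skeleton $\Sk$.

All branch points of $T_I$ and both ends of every $s$-segment are marked. So each link is a stem, a long edge, or a \emph{jump}, by which we mean a link that replaces a stretch of consecutive edges in one $s$-segment. These stretches are edge-disjoint.

The paths $P_1,\dots,P_I$ have at most $N+I$ segments. Each index $i\leq I$ accounts for at most one mark in the interior of a segment. This mark is the end of its stem in $T_{i-1}$, or $\z_i$ itself if $P_i$ is empty. Hence there are at most $N+2I$ jumps and at most $2N+3I$ links. If $\ell^*$ denotes the largest level in the stretch replaced by a jump, we also get
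\begin{equation}\label{eq:jumps}
\sum_{\text{jumps}}\ell^*\leq sI+\sum_{i\leq I}\ \sum_{s\text{-segments }R\text{ of }P_i}\ell(R).
\end{equation}

\emph{Step 3: its score.}
Let $j:=\lceil(s+s_0)^\Delta\rceil$. Then $j\geq s$ and $1\leq\log j\leq C\log(s+s_0)$. We use one term of \eqref{eq:omega} for each type of link.
\begin{itemize}
\item A jump that replaces $u$ edges has level at most $\ell^*+d\log u$, where $1\leq\ell^*\leq j$. Since $\log u\leq\log j+u/j$,
\[
-\log\omega\leq\ell^*+2\log\ell^*+3d\log u\leq\ell^*+(3d+2)\log j+3du/j .
\]
\item A long edge $e$ has $-\log\omega\leq-(\delta-1)\ell_e+2\log\ell_e+\sigma\delta\log(wv)$.
\item A stem has $-\log\omega\leq\sigma\log v$.
\end{itemize}
A vertex belongs to at most two long edges and is the child in at most one stem. So the terms involving the logarithm of its weight $w$ add up to at most $5\sigma\log w\leq bw^\eta+C$. After subtracting them, its vertex factor still contributes at least $bw^\eta-C-w/j$ to $\log\score_j(\Sk)$. The numbers $u$ add up to at most $n\leq w(T)$. Altogether,
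\begin{align*}
\log\score_j(\Sk)\geq{}&b\sum_{i\leq I}w_i^\eta-\sum_{\text{jumps}}\ell^*+\sum_{e\text{ long}}\big((\delta-1)\ell_e-2\log\ell_e\big)\\
&-C(N+I)\log j-(3d+1)\frac{w(T)}j .
\end{align*}
By \eqref{eq:Z}, the left-hand side is at most $\log Z+2\log j$. Now use \eqref{eq:jumps}, the bound $I\geq1$, and the fact that long edges have $\ell_e>s$. If the constant $A$ in the definition of $r$ is large enough, independently of $s_0$, we obtain
\begin{equation}\label{eq:resolution}
5\sum_{i:\,t_i>s}t_i\leq\log Z+\frac{(3d+1)\,w(T)}{(s+s_0)^\Delta}+\sum_{i:\,t_i>s}\big(U_{P_i}(s)+s+r(s)\big).
\end{equation}

\emph{Step 4: integration over $s$.}
Multiply \eqref{eq:resolution} by $\psi'(s)$ and integrate over $[0,t_1)$. Write
\[
\Sigma:=\sum_{i=1}^nt_i\psi(t_i),\qquad\epsilon(s_0):=(3d+1)\int_0^\infty\frac{\psi'(s)}{(s+s_0)^\Delta}\dd s .
\]
The left-hand side becomes $5\Sigma$, and the term with $w(T)$ contributes at most $\epsilon(s_0)w(T)$. The other terms are bounded as follows, with $C'$ depending on $s_0$.
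\begin{itemize}
\item The terms $U_{P_i}$ contribute at most $\Sigma+C'n$, by Lemma~\ref{lem:path}.
\item The terms $s$ contribute at most $\Sigma$.
\item The terms $r(s)$ contribute at most $\Sigma+C'n$, because $r(t)\psi(t)\leq t\psi(t)+C'$ for all $t\geq0$.
\item The term $\log Z$ contributes $\psi(t_1)\log Z\leq t_1\psi(t_1)+\psi(\log Z)\log Z\leq\Sigma+C(\log Z)^\Delta$.
\end{itemize}
Therefore
\[
\Sigma\leq\epsilon(s_0)w(T)+2C'n+C(\log Z)^\Delta .
\]
On the other hand, $t\psi(t)\geq\Delta g^{\Delta-1}t^\Delta\geq t^\Delta/2$, so $\Sigma\geq\frac12(b/5)^\Delta w(T)$. The function $\psi'$ is integrable near zero and of order $s^{\Delta-2}$ at infinity. By dominated convergence, $\epsilon(s_0)\to0$ as $s_0\to\infty$. Fixing $s_0$ with $\epsilon(s_0)\leq\frac14(b/5)^\Delta$ proves the lemma.
\end{proof}

\section{Extinction time on finite restrictions}\label{sec:finite}
Let $\GG_n$ be the subgraph of $\GG$ induced by the vertices located in $[-n^{1/d}/2,n^{1/d}/2]^d$. Let $\tau_n$ be the extinction time on $\GG_n$ when all vertices are initially infected. Gracar and Grauer \cite[Theorem~3.1]{GG} proved that $\tau_n$ is at least exponential in $n$, at every rate, for their ultrasmall graphs. For $\delta<2$ we can characterise this property.

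\begin{theorem}\label{thm:finite}
Let $\GG$ be supercritical and satisfy Assumption~\ref{ass}.
\begin{enumerate}
\item[(a)] If \eqref{eq:M} fails, then for every $\lambda>0$ there is $c>0$ such that $\P(\tau_n\geq e^{cn})\to1$ as $n\to\infty$.
\item[(b)] If \eqref{eq:M} holds, then there are $\lambda_0,C>0$ such that $\P\big(\tau_n\leq\exp(C(\log n)^\Delta)\big)\to1$ as $n\to\infty$, for all $\lambda\leq\lambda_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The exponent in (b) cannot be improved in general. If $-\log\P(W>w)\asymp w^\eta$, then with high probability $\GG_n$ contains a star with $c(\log n)^\Delta$ leaves. By \eqref{eq:lit}, this star alone holds the infection for a time $\exp(c'(\log n)^\Delta)$.
\end{remark}

For part (a) we need a line whose length is proportional to the volume.

\begin{prop}\label{prop:line}
In the setting of Theorem~\ref{thm:finite}(a), fix $\lambda>0$ and let $\beta$ and $k'$ be as in Lemma~\ref{lem:good}. There is $c>0$ such that, with probability tending to one, $\GG_n$ contains a $(k',\beta k')$-line of length at least $cn$.
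\end{prop}

\begin{proof}
Choose $H$ with $V_H\leq n/\log n<2^dV_H$. For large $n$, the box contains $J$ distinct $H$-cubes, where $n/(2V_H)\leq J\leq n$. In particular $J\to\infty$. Let $X_1,\dots,X_J$ be the lengths of their local chains from Lemma~\ref{lem:chain}(b). The variables $X_i/B_H$ are independent, lie in $[0,1]$ and have mean at least $\rho/4$. By Chebyshev's inequality, $\sum_iX_i\geq\rho JB_H/5$ with probability tending to one.

Now apply Lemma~\ref{lem:chain}(a) with $V=n$. Its failure probability is at most $n\exp(-cn^{2-\delta}/(\log n)^6)$, which tends to zero. So with probability tending to one, the box contains a chain of length at least
\[
\Big(\frac\rho5-\frac2{H^2}\Big)JB_H\geq\frac{\rho\,n}{12\,V_{h+2}} .
\]
Since $h$ does not depend on $n$, Lemma~\ref{lem:good} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Part (a) follows from Proposition~\ref{prop:line} and Lemma~\ref{lem:stars}(b).

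For (b), let $Z_\x$ be the variable of Proposition~\ref{prop:upper} for the graph $\GG$ rooted at $\x$. By Mecke's formula, $\E\sum_{\x\in\GG_n}Z_\x=n\,\E_\0Z$. So this sum is at most $n^2$ with probability tending to one. On that event $\GG_n$ has at most $n^2$ vertices, and each has $Z_\x\leq n^2$. Additivity and monotonicity of the process then give, for $\lambda\leq\lambda_0$,
\[
\E[\tau_n\mid\GG]\leq\sum_{\x\in\GG_n}\E[\tau^\x\mid\GG]\leq n^2\exp\big(C(2\log n)^\Delta\big).
\]
As $\Delta>1$, Markov's inequality completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BHSV} A.~Barnier, P.~Hoscheit, M.~Salvi and E.~Vergu. The contact process on scale-free percolation. arXiv:2505.10582.
\bibitem{Ber} N.~Berger. Transience, recurrence and critical behavior for long-range percolation. \emph{Comm. Math. Phys.} 226 (2002).
\bibitem{BBCS} N.~Berger, C.~Borgs, J.~Chayes and A.~Saberi. On the spread of viruses on the internet. \emph{Proc. SODA} (2005).
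\bibitem{BNNS} S.~Bhamidi, D.~Nam, O.~Nguyen and A.~Sly. Survival and extinction of epidemics on random graphs with general degree. \emph{Ann. Probab.} 49 (2021).
\bibitem{Bis} M.~Biskup. On the scaling of the chemical distance in long-range percolation models. \emph{Ann. Probab.} 32 (2004).
\bibitem{BL} M.~Biskup and J.~Lin. Sharp asymptotic for the chemical distance in long-range percolation. \emph{Random Structures Algorithms} 55 (2019).
\bibitem{Can} V.~H. Can. Contact process on one-dimensional long range percolation. \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{CD} S.~Chatterjee and R.~Durrett. Contact processes on random graphs with power law degree distributions have critical value 0. \emph{Ann. Probab.} 37 (2009).
\bibitem{CL} M.~Chebunin and G.~Last. On the uniqueness of the infinite cluster and the cluster density in the Poisson driven random connection model. \emph{Electron. J. Probab.} 30 (2025).
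\bibitem{CGGK} J.~T. Cox, A.~Gandolfi, P.~Griffin and H.~Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{DHH} M.~Deijfen, R.~van der Hofstad and G.~Hooghiemstra. Scale-free percolation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013).
\bibitem{Dur} R.~Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12 (1984).
\bibitem{GG} P.~Gracar and A.~Grauer. The contact process on scale-free geometric random graphs. \emph{Stochastic Process. Appl.} 173 (2024). arXiv:2208.08346.
\bibitem{GGM} P.~Gracar, A.~Grauer and P.~M\"orters. Chemical distance in geometric random graphs with long edges and scale-free degree distribution. \emph{Comm. Math. Phys.} 395 (2022).
\bibitem{HD} X.~Huang and R.~Durrett. The contact process on random graphs and Galton--Watson trees. \emph{ALEA} 17 (2020).
\bibitem{JLM1} B.~Jahnel, L.~L\"uchtrath and C.~M\"onch. Phase transitions for contact processes on one-dimensional networks. Preprint (2025).
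\bibitem{JLM2} B.~Jahnel, L.~L\"uchtrath and C.~M\"onch. Vanishing bond-percolation threshold implies vanishing contact-process threshold. arXiv:2611.27354.
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press (2017).
\bibitem{Lig} T.~M. Liggett. \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer (1999).
\bibitem{LSS} T.~M. Liggett, R.~Schonmann and A.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).
\bibitem{LMSV} A.~Linker, D.~Mitsche, B.~Schapira and D.~Valesin. The contact process on random hyperbolic graphs: metastability and critical exponents. \emph{Ann. Probab.} 49 (2021).
\bibitem{MS} L.~M\'enard and A.~Singh. Percolation by cumulative merging and phase transition for the contact process on random graphs. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{MVY} T.~Mountford, D.~Valesin and Q.~Yao. Metastable densities for the contact process on power law random graphs. \emph{Electron. J. Probab.} 18 (2013).
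\bibitem{NS} C.~M. Newman and L.~S. Schulman. One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\leq2$. \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{Puha} A.~Puha. A reversible nearest particle system on the homogeneous tree. \emph{J. Theoret. Probab.} 12 (1999).
\bibitem{Tra} P.~Trapman. The growth of the infinite long-range percolation cluster. \emph{Ann. Probab.} 38 (2010).
\end{thebibliography}

\end{document}
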